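\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\bg}{\mathbf g}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\spa}{span}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Blowup faster than the pseudoconformal rate by a power]{Blowup faster than the pseudoconformal rate by a power for the mass critical NLS in two dimensions}
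\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing cubic NLS on $\R^2$. For every sufficiently large integer $m$ we construct a solution with finite energy and finite variance that blows up at a finite time $T$ with $\|\nabla u(t)\|_2\sim (T-t)^{-1-\frac1{m-1}}$. The rates previously known exceed the pseudoconformal rate $(T-t)^{-1}$ by at most a logarithm. Our solution is the pseudoconformal image of a global tower of two vortex solitons, in which the inner vortex concentrates at the center of the outer one. The proof relies on a mode by mode spectral analysis of the vortices, the Hamiltonian structure of the linearized flow, and an averaged energy estimate. It uses no spectral hypothesis and no numerical computation.
\end{abstract}
\maketitle

\section{Introduction}

We consider the initial value problem
\begin{equation*}\tag{NLS}
\begin{cases}
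(i\partial_t+\Delta)u+|u|^2u=0,\quad (t,x)\in\R\times\R^2,\\
u(t_0)=u_0\in H^1(\R^2).
\end{cases}
\end{equation*}
By a solution we mean a strong solution $u\in C_tH^1_x$. It can be continued as long as $\|\nabla u(t)\|_2$ stays bounded, and it conserves the mass and the energy
\[
M(u)=\int_{\R^2}|u|^2dx,\qquad E(u)=\int_{\R^2}\tfrac12|\nabla u|^2-\tfrac14|u|^4\,dx.
\]
The flow preserves $H^2$ and $\Sigma=\{u\in H^1: xu\in L^2\}$. In $\Sigma$ we have the Virial identity
\begin{equation}\label{virial}
\tfrac{d^2}{dt^2}\|xu\|_2^2=4\tfrac d{dt}\Im\int\bar u\,x\cdot\nabla u\,dx=16E(u).
\end{equation}
The equation is mass critical, since the scaling $u\to\lambda^{-1}u(t/\lambda^2,x/\lambda)$ does not change $M$. It is also invariant under the pseudoconformal transformation
\begin{equation}\label{pc}
u(t,x)\to \tfrac1{|t|}e^{-\frac{i|x|^2}{4|t|}}u\bigl(\tfrac1{|t|},\tfrac x{|t|}\bigr),\qquad t<0.
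\end{equation}
These facts can be found in \cite{Caz}.

A basic question is how fast $\|\nabla u(t)\|_2$ can grow near a finite blowup time $T$. There is no blowup below the mass of the ground state \cite{W83}. At that mass, blowup solutions are pseudoconformal images of the ground state \cite{M93}, and they have the rate $(T-t)^{-1}$. This pseudoconformal rate is shared by the multi-point solutions of Merle \cite{M90} (see also \cite{CSZ}) and by the solutions of Bourgain--Wang \cite{BW}. The stable log-log regime of Perelman \cite{P} and Merle--Rapha\"el \cite{MR05,MR06} is slower. Rapha\"el \cite{R} proved that, slightly above the ground state mass, every other blowup solution obeys $\|\nabla u(t)\|_2\gtrsim(T-t)^{-1}$. The fastest rate that we know of in the literature is the following.

\begin{theorem}[Martel--Rapha\"el \cite{MaR}]
There exist $H^1$ solutions of NLS that blow up at a finite time $T$ with
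\[
\|\nabla u(t)\|_2\sim\frac{|\log(T-t)|}{T-t}.
\]
\end{theorem}

These solutions consist of ground states of equal size at the vertices of a shrinking polygon. The bubbles interact through exponentially small tails, which is why the gain is only logarithmic. For the mass critical gKdV equation there is a whole range of faster power rates \cite{MMR}. For NLS it has, to our knowledge, remained open whether an $H^1$ solution can beat the pseudoconformal rate by any power of $T-t$. Our goal in this paper is to show that it can.

Before stating the results, we introduce some notations. For an integer $\ell\ne0$, let $Q_\ell=q_\ell(r)e^{i\ell\theta}$, $q_\ell>0$, be the vortex soliton with winding number $\ell$. It is the unique $H^1$ solution of this form \cite{Mi05} to
\[
-\Delta Q_\ell+Q_\ell=|Q_\ell|^2Q_\ell .
\]
We write $\bg_{\gamma,\mu}v(x)=e^{i\gamma}\mu^{-1}v(x/\mu)$.

\begin{theorem}\label{thm:main1}
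There exists $m_0$ such that for every integer $m\ge m_0$, NLS has a solution $u\in C([-1,0);\Sigma)$ which blows up at $t=0$ with
\[
c\,|t|^{-1-\frac1{m-1}}\le\|\nabla u(t)\|_2\le C\,|t|^{-1-\frac1{m-1}},\qquad -1\le t<0,
\]
for some $c,C>0$. Moreover, $|u(t)|^2\rightharpoonup M(u)\delta_0$ as $t\to0^-$.
\end{theorem}

Through \eqref{pc}, this follows from the existence of a pure two-bubble tower with bounded variance.

\begin{theorem}\label{thm:main2}
Let $m\ge m_0$ and $n=-\lfloor 2m/9\rfloor$. There exist a solution $u\in C([0,\infty);\Sigma)$ of NLS and continuous functions $\gamma,\Theta,\mu,\lambda$ such that
\[
\|u(t)-\bg_{\gamma(t),\mu(t)}Q_m-\bg_{\Theta(t),\lambda(t)}Q_n\|_{H^1}\lsm\lambda(t)^m,
\]
\[
\lambda(t)\sim(1+t)^{-\frac1{m-1}},\qquad|\mu(t)-1|\lsm\lambda(t),\qquad \sup_{t\ge0}\|xu(t)\|_2<\infty .
\]
\end{theorem}

\begin{remark}
1. Two-bubble towers are known for the energy critical NLS, by the work of Jendrej \cite{J} and Jendrej--Li--Xu \cite{JLX}. There both bubbles are static and interact at first order. Here their relative phase rotates at speed $\lambda^{-2}$, and the interaction is of second order.

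2. Our solutions have the large mass $M(Q_m)+M(Q_n)$, and $m_0$ comes from a compactness argument. We do not decide whether such rates occur near the ground state mass, or whether the exponent can be arbitrarily large.
\end{remark}

In the rest of the introduction we describe the mechanism and the steps of the proof.

The outer vortex vanishes like $|x|^m$ at the origin. A bubble of size $\lambda\ll1$ placed there lowers the energy by a multiple of $\lambda^{2m}$. Both vortices have zero energy at every scale, so this small gain drives the motion. On the zero energy level we expect $\dot\lambda^2\sim\lambda^{2m}$, which is the law in Theorem \ref{thm:main2}.

Our starting point for the proof is the method used by Yang--Zeng--Zhang \cite{YZZ} for threshold solutions of NLS with an inverse square potential. They count the non-positive directions of the Hessian one angular mode at a time. The theory of Lin--Zeng \cite{LZ} then splits the linearized flow into a finite dimensional part and a part on which it is an isometry for the energy. This is enough to construct special solutions, without dispersive estimates for the linearized operator. In Section 3 we do such a count for both vortices, in a class of functions with a discrete rotation symmetry. The role of the inverse square potential is played by the centrifugal term. We use Mizumachi's description \cite{Mi07} of large vortices as thin rings. The ratio $|n|/m\approx2/9$ is chosen so that the inner vortex has no unstable direction, while the negative directions of the outer vortex, outside its own angular mode, are all hyperbolic.

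The main difficulty is that the bubbles have the frequencies $1$ and $\lambda^{-2}$ and the same center. No combination of mass and energy is stationary at both, and a spatially localized mass varies too fast. We get around this by taking the isometry a step further. It gives a functional calculus for the inner linearized operator, and hence many conserved quadratic forms. One of them, the quasi-particle number of Bogoliubov theory, agrees with the mass away from the bubble. Subtracting a multiple of it from the inner Hessian changes the frequency $\lambda^{-2}$ into $1$. The result can be glued to the outer Hessian with a negligible error.

In Section 4 we build the approximate solution, and in Section 5 we derive the law of $\lambda$. In Section 6 we prove the energy estimate. It contains terms of critical size, which we control by averaging along the inner linear flow. The solution is constructed in Section 7. There we follow the backward compactness scheme of Merle \cite{M90}, as developed in \cite{RS,MaR,J}, and the topological argument of C\^ote--Martel--Merle \cite{CMM}. Three technical proofs are placed in the Appendix.

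\section{Preliminaries}

\textbf{Notations.} The following symbols are used throughout.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|l}
\hline
$n=-\lfloor2m/9\rfloor$, \ $J=m-n$ & $W=Q_m$, \ $Q=Q_n$\\
$f(u)=|u|^2u$ & $f'(U)w=2|U|^2w+U^2\bar w$\\
$L_\ell=-\Delta+1-f'(Q_\ell)$ & $V=f'(Q)$, \ $L=L_n$, \ $\cL=-iL$\\
$\Lambda=1+y\cdot\nabla$ & $I=\||y|Q\|_2^2$\\
$\langle v,w\rangle=\Re\int v\bar w$ & $\|w\|_\sigma^2=\|\nabla w\|_2^2+\sigma^2\|w\|_2^2$\\
$\jy=\sqrt{1+|y|^2}$ & $\cJ=\diag(1,-1)$\\
\hline
\end{tabular}
\end{center}
Hermitian $L^2$ products are written $(\cdot,\cdot)$. We say that $g(r)e^{i\ell\theta}$ is in mode $\ell$.

\textbf{Spaces.} From now on $L^2$, $H^s$ and $\dot H^1$ consist of functions whose modes lie in $m+J\mathbb Z$. Equivalently, a rotation by $2\pi/J$ multiplies them by $e^{2\pi im/J}$, so NLS preserves this class. It contains the mode $n$, and all its other modes satisfy $|\ell|\ge m$. Let $X^\perp$ denote the functions with no mode $n$ component. By the Hardy, Sobolev and Gagliardo--Nirenberg inequalities, for $2\le p<\infty$,
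\begin{equation}\label{hardy}
\||y|^{-1}w\|_2+\|\jy^{-1}w\|_p\lsm\|\nabla w\|_2,\qquad\|w\|_p\lsm\sigma^{-2/p}\|w\|_\sigma .
\end{equation}
We call a real-linear operator $K$ \emph{localized} if $\|e^{c\jy}Kw\|_2\lsm\|e^{-c\jy}w\|_2$ for some $c>0$. Then $\jy K:\dot H^1\to L^2$ is compact. We will often use that a compact perturbation of a scalar product is coercive on any closed subspace on which it is positive definite.

\textbf{Vortex solitons.} Each $Q_\ell$ is smooth and decays exponentially together with its derivatives, and $r^{-|\ell|}q_\ell(r)$ has a positive limit at $r=0$. We have $E(Q_\ell)=0$ and
\begin{equation}\label{alg}
L_\ell(iQ_\ell)=0,\qquad L_\ell\Lambda Q_\ell=-2Q_\ell,\qquad L_\ell(i|y|^2Q_\ell)=-4i\Lambda Q_\ell .
\end{equation}
The next lemma is the cubic case of \cite[Theorem 1]{Mi07}.

\begin{lemma}[\cite{Mi07}]\label{lem:ring}
Let $R_\ell=\sqrt2|\ell|$. As $|\ell|\to\infty$,
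\[
\sup_{r>0}\bigl|q_\ell(r)-\sqrt3\sech\bigl(\sqrt{3/2}\,(r-R_\ell)\bigr)\bigr|\to0 .
\]
\end{lemma}

As shown in the Appendix, it follows that, uniformly for large $|\ell|$,
\begin{equation}\label{ringdecay}
q_\ell(r)+|\ell|^{-1}|rq_\ell'(r)|\le Ce^{-c|r-R_\ell|}.
\end{equation}

\textbf{The line soliton.} On $\R$, let
\[
l_+=-\partial_x^2+1-6\sech^2x,\qquad l_-=-\partial_x^2+1-2\sech^2x .
\]
We record some classical facts, see \cite{W85,CGNT}. The spectrum of $l_+$ is $\{-3,0\}\cup[1,\infty)$, with eigenfunctions $\sech^2$ and $\sech'$. The spectrum of $l_-$ is $\{0\}\cup[1,\infty)$, with eigenfunction $\sech$. The operator $l_+$ is positive definite on $\{\sech,\sech'\}^\perp$. Finally, $l_-l_+$ has no eigenvalue in $(0,1)$.

\section{Spectral analysis for the linearized operators around the vortices}

For an integer $h\ge1$, consider the functions $e^{i\ell\theta}(\varphi_1(r)e^{ih\theta}+\overline{\varphi_2(r)}e^{-ih\theta})$. On them, $L_\ell$ acts on $\varphi=(\varphi_1,\varphi_2)$ as
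\[
L_{\ell,h}=-\partial_r^2-\frac1r\partial_r+1+\frac1{r^2}\begin{pmatrix}(\ell+h)^2&0\\0&(\ell-h)^2\end{pmatrix}-q_\ell^2\begin{pmatrix}2&1\\1&2\end{pmatrix},
\]
and $-iL_\ell$ acts as $-i\cJ L_{\ell,h}$. The case $h=0$ describes the function $\varphi_1e^{i\ell\theta}$, with $\varphi_2=\bar\varphi_1$.

Let $|\ell|\to\infty$ and $h/\ell\to k$. We use the variable $x=\sqrt{3/2}\,(r-R_\ell)$ and set $\varphi_\pm=(\varphi_1\pm\varphi_2)/\sqrt2$. By Lemma \ref{lem:ring}, the coefficients of $\frac23L_{\ell,h}$ converge locally uniformly to those of the operator with quadratic form
\[
\mathfrak q_k(\varphi)=\bigl((l_++\tfrac{k^2}3)\varphi_+,\varphi_+\bigr)+\bigl((l_-+\tfrac{k^2}3)\varphi_-,\varphi_-\bigr)+\tfrac{4k}3\Re(\varphi_+,\varphi_-).
\]

\begin{lemma}\label{lem:limit}
Let $|\ell|\to\infty$, $h/\ell\to k$, and let $\varphi^\ell\neq0$ have finite energy.

a) If $(L_{\ell,h}\varphi^\ell,\varphi^\ell)\le0$, then suitable multiples of $\varphi^\ell$ converge locally uniformly in $x$, along a subsequence, to some $\varphi\in H^1(\R)\setminus\{0\}$ with $\mathfrak q_k(\varphi)\le0$. Orthogonality to functions which converge in the variable $x$ and are $O(e^{-c|x|})$ passes to the limit.

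b) If $h=0$ and $L_{\ell,0}\varphi^\ell=\pm\cJ\varphi^\ell$, the same convergence holds, and $\varphi\ne0$ solves the limiting equation.
\end{lemma}

\begin{proof}
Normalize $\int q_\ell^2|\varphi^\ell|^2r\,dr=R_\ell$. Then
\[
\int\bigl(|\partial_r\varphi^\ell|^2+\omega|\varphi^\ell|^2\bigr)\frac{r\,dr}{R_\ell}\le3,
\]
with $\omega=1$ in case a) and $\omega=\ell^2/r^2$ in case b). So a subsequence converges weakly in $H^1_{loc}$ to some $\varphi\in H^1(\R)$. By \eqref{ringdecay}, $q_\ell^2/\omega\to0$ as $|x|\to\infty$, uniformly in $\ell$. Hence the terms containing $q_\ell^2$ converge, and $\varphi\ne0$. The other terms of the form are lower semicontinuous. The remaining assertions are immediate.
\end{proof}

\begin{lemma}\label{lem:own}
For large $|\ell|$, the form $\langle L_\ell w,w\rangle$ is non-negative on the functions in mode $\ell$ with $\langle w,Q_\ell\rangle=0$. It vanishes there only on $\spa_\R\{iQ_\ell,\Lambda Q_\ell\}$.
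\end{lemma}

\begin{proof}
Real and imaginary radial profiles decouple. For imaginary profiles the claim holds because $q_\ell$ is a positive zero mode. For real profiles, Lemma \ref{lem:limit} and the properties of $l_+$ show that the form is positive definite on $Y=\{q_\ell,\sech'x\}^\perp$. This space has codimension at most one in $q_\ell^\perp$. By \eqref{alg}, $\Lambda q_\ell\in q_\ell^\perp$ is $L_\ell$-orthogonal to all of $q_\ell^\perp$. Hence $q_\ell^\perp=Y\oplus\R\Lambda q_\ell$, and the claim follows.
\end{proof}

We first treat the outer vortex.

\begin{proposition}\label{prop:outer}
Let $m$ be large. There are real-linear functionals $\xi_j^\pm:L^2\to\C$, $j=1,2$, given by pairings with Schwartz functions in the modes $m+jJ$ and $m-jJ$, such that
\begin{equation}\label{hyp}
\xi_j^\pm(-iL_mw)=\zeta_j^\pm\xi_j^\pm(w),\qquad\pm\Re\zeta_j^\pm>0.
\end{equation}
Writing $\xi^\pm=(\xi_1^\pm,\xi_2^\pm)$, we have for all $w\in H^1$
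\begin{equation}\label{coerW}
\begin{split}
\langle L_mw,w\rangle\ge c\|w\|_{H^1}^2-C\bigl(&\langle w,W\rangle^2+\langle w,iW\rangle^2+\langle w,\Lambda W\rangle^2\\
&+|\xi^+(w)|^2+|\xi^-(w)|^2\bigr).
\end{split}
\end{equation}
Moreover, there is $Y_j\in C_c^\infty$ in mode $m+jJ$ with $\xi_j^-(\alpha Y_j)=\alpha$ for all $\alpha\in\C$.
\end{proposition}

\begin{proof}
The mode $m$ is covered by Lemma \ref{lem:own}. It remains to study $L_{m,jJ}$ for $j\ge1$, for which $k=11j/9$.

\textbf{Case 1.} $j\ge3$. Since $l_+\ge-3$ and $l_-\ge0$, the form $\mathfrak q_k$ is positive definite when $(\frac{k^2}3-3)\frac{k^2}3>\frac{4k^2}9$, that is, when $k^2>13$. For $j=3$ we have $k^2=121/9>13$. By Lemma \ref{lem:limit}, $L_{m,3J}$ is positive definite for large $m$. Both $|m+jJ|$ and $|m-jJ|$ increase with $j\ge1$, so the same holds for all $j\ge3$.

\textbf{Case 2.} $j=1,2$. Now $1<k<3$. Suppose $\varphi_+\perp\sech^2$. Even and odd functions decouple in $\mathfrak q_k$. On the even part we have $l_+\ge1$ and $l_-\ge0$. On the odd part we have $l_+\ge0$ and $l_-\ge1$. As $(1+\frac{k^2}3)\frac{k^2}3>\frac{4k^2}9$ for $k>1$, we get $\mathfrak q_k(\varphi)>0$ unless $\varphi=0$. By Lemma \ref{lem:limit}, for large $m$,
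\begin{equation}\label{index}
\text{$L_{m,jJ}$ is not non-positive on any subspace of complex dimension 2.}
\end{equation}

Since $0<k^2/3<3$, the operator $l_-+k^2/3$ is positive definite and $l_++k^2/3$ has a negative direction. Minimizing $((l_++k^2/3)g,g)/((l_-+k^2/3)^{-1}g,g)$ shows that their product has a negative eigenvalue. This is the transverse instability of \cite{ZR}. The last term of $\mathfrak q_k$ equals $\frac{2k}3(\cJ\varphi,\varphi)$, so it only shifts the spectrum by a real constant. Thus the limit of $\cJ L_{m,jJ}$ has a non-real eigenvalue. By Lemma \ref{lem:persist}, $\cJ L_{m,jJ}$ has a non-real eigenvalue $z$ for large $m$.

Let $\chi$ be an eigenvector for $z$. Then $\bar\chi$ is one for $\bar z$, and both correspond to Schwartz functions on $\R^2$. Taking the imaginary part of $(L_{m,jJ}\chi,\chi)=z(\cJ\chi,\chi)$ shows that both sides vanish, and likewise for $\bar\chi$. By \eqref{index}, the form is not identically zero on $\spa\{\chi,\bar\chi\}$, so it has signature $(1,1)$ there. By \eqref{index} again, it is positive definite on the $L_{m,jJ}$-orthogonal complement. This complement is
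\[
\{\varphi:\ (\cJ\varphi,\chi)=(\cJ\varphi,\bar\chi)=0\}.
\]
We let $\xi_j^\pm$ be these two functionals. They satisfy \eqref{hyp} with $\{\zeta_j^+,\zeta_j^-\}=\{-i\bar z,-iz\}$. The first component of $\chi$ is not identically zero, since otherwise the coupling would force $\chi=0$. This gives $Y_j$.

We have shown that $L_m$ is positive definite where all the functionals in \eqref{coerW} vanish. Estimate \eqref{coerW} follows by compactness.
\end{proof}

We turn to the inner vortex. By Lemma \ref{lem:own} and \eqref{alg}, $L$ has no kernel among the real profiles in mode $n$. So there is an exponentially decaying $\rho$ of this type with $L\rho=|y|^2Q$. We have
\begin{equation}\label{pairings}
\langle\Lambda Q,Q\rangle=0,\qquad\langle\Lambda Q,|y|^2Q\rangle=-I,\qquad\langle\rho,Q\rangle=I/2 .
\end{equation}
The space $X_0=\spa_\R\{iQ,\Lambda Q,i|y|^2Q,\rho\}$ is invariant under $\cL$. By \eqref{pairings}, the symplectic form $\langle i\cdot,\cdot\rangle$ is nondegenerate on it. Let $P$ be the projection along $X_0$ onto $\{Q,i\Lambda Q,|y|^2Q,i\rho\}^\perp$. It commutes with $\cL$, and $1-P$ is localized.

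We complexify real-linear operators by identifying $w$ with $(w,\bar w)/\sqrt2$. Then $\cL$ becomes $-iH$, where $H=\cJ L$. If $H\varphi=\kappa\varphi$ with $\kappa\in\R$ and $\varphi\in H^2$, the Virial theorem for the self-adjoint operator $L-\kappa\cJ$ gives
\begin{equation}\label{vireig}
2\|\nabla\varphi\|_2^2=-((y\cdot\nabla V)\varphi,\varphi).
\end{equation}

\begin{proposition}\label{prop:inner}
Let $m$ be large. Then

a) $|\langle Vw,w\rangle|\le\frac9{10}\|\nabla w\|_2^2$ on $X^\perp$, and $\langle Lw,w\rangle\sim\|w\|_{H^1}^2$ on $PH^1$.

b) $\pm1$ are not eigenvalues of $H$, and $H$ has no eigenvalue in $[-2,2]$ on $X^\perp$.
\end{proposition}

\begin{proof}
In this proof, constants are independent of $m$. By Lemma \ref{lem:ring} and \eqref{ringdecay},
\[
\sup3r^2q_n^2=(18+o(1))n^2=(\tfrac89+o(1))m^2 .
\]
On $X^\perp$ we have $m\|w/r\|_2\le\|\nabla w\|_2$. This gives the first claim in a). The second follows from it, Lemma \ref{lem:own} and \eqref{pairings}.

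Suppose $\pm1$ were an eigenvalue in mode $n$ for arbitrarily large $m$. Then Lemma \ref{lem:limit} b) would give the eigenvalue $(2/3)^2$ for $l_-l_+$, which is impossible.

Now let $H\varphi=\kappa\varphi$ on $X^\perp$ with $|\kappa|\le2$. Let $\eta=10^{-3}$. Take a radial cutoff $\chi$ equal to $1$ for $r\le(1+\eta)R_n$, supported in $r\le(1+2\eta)R_n$, with $|\nabla\chi|\lsm1/m$. Testing the equation against $\chi^2\varphi$ gives
\[
\|\nabla(\chi\varphi)\|_2^2-(1+3\|q_n\|_\infty^2)\|\chi\varphi\|_2^2\le\|\varphi\nabla\chi\|_2^2\lsm m^{-2}\|\nabla\varphi\|_2^2.
\]
The left side is at least $\bigl(\frac{81}{8(1+2\eta)^2}-10-o(1)\bigr)\|\chi\varphi\|_2^2$, and this coefficient is positive. Hence $\|\chi\varphi\|_2^2\lsm m^{-2}\|\nabla\varphi\|_2^2$. By \eqref{vireig} and \eqref{ringdecay},
\[
\|\nabla\varphi\|_2^2\lsm m\|\chi\varphi\|_2^2+o(1)\|\varphi/r\|_2^2=o(1)\|\nabla\varphi\|_2^2 .
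\]
Therefore $\varphi=0$ for large $m$.
\end{proof}

From now on we fix $m$ so large that the above results hold, and constants may depend on $m$. We have not excluded eigenvalues of $H$ in general, and we will not need to.

\begin{proposition}\label{prop:forms}
The eigenvectors of $H$ on $PL^2$ span a finite dimensional space $X_d$ of Schwartz functions. There are symmetric operators
\[
A=1+K_0,\qquad B=-\Delta+K,
\]
such that $K_0$ and $K$ are localized, $AX_0=BX_0=0$, and
\begin{equation}\label{cons}
\langle Aw,\cL w\rangle=\langle Bw,\cL w\rangle=0,\qquad\langle Bw,w\rangle\sim\|\nabla Pw\|_2^2
\end{equation}
for $w$ smooth and decaying. On $X_d$ we have $B=A$ and $-iA=\cL|H|^{-1}$. The flow $e^{s\cL}$ is a group of isometries of $(P\dot H^1,\langle B\cdot,\cdot\rangle)$, and its spectrum is purely continuous on the orthogonal complement of $X_d$.
\end{proposition}

\begin{proof}
Step 1. \emph{Functional calculus.} The group $e^{s\cL}$ preserves the scalar product $(L\cdot,\cdot)$ on $PH^1$. So $H$ is self-adjoint for this product, and it is an isomorphism from $PH^1$ onto $PH^{-1}$. Interpolating between these two spaces, we see that $(L|H|^{-1}\cdot,\cdot)$ is an equivalent scalar product on $PL^2$, for which $H$ is self-adjoint with domain $PH^2$. Its essential spectrum is $\{|\kappa|\ge1\}$. Since $\cJ P=P^*\cJ$, this scalar product is given by
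\[
A=\cJ\sgn(H)P .
\]
More generally, let $g$ be real and odd. Then $\cJ g(H)P$ is the complexification of a symmetric real-linear operator, which vanishes on $X_0$ and whose quadratic form is conserved by $e^{s\cL}$.

Step 2. \emph{$A-1$ is localized.} Let $H_0=\cJ(1-\Delta)$ and $\tilde H=HP+(1-P)=H_0+\tilde V$. Here $\tilde V$ is localized, and $\tilde H$ is invertible and self-adjoint for an equivalent scalar product on $L^2$. Denote by $G_0$ and $\tilde G$ the resolvents of $H_0$ and $\tilde H$ at $it$. Then
\[
\sgn\tilde H-\cJ=\frac1\pi\int_\R(\tilde G-G_0)\,dt=-\frac1\pi\int_\R G_0\tilde V(1-\tilde G\tilde V)G_0\,dt .
\]
The operator $\tilde G$ is bounded uniformly in $t$. The kernel of $G_0$ shows that $e^{\pm c\jy}G_0e^{\mp c\jy}=O(\langle t\rangle^{-1})$ for small $c$. So the integral is localized. As $\sgn\tilde H=\sgn(H)P+1-P$, the claim follows.

Step 3. \emph{A decay property.} Let $w\in\dot H^1$, and suppose $\Delta w$ decays exponentially in $L^2$. The Fourier transform of $\Delta w$ is smooth and has only modes $|\ell|\ge2$. Hence it is $O(|\xi|^2)$, and $w\in H^2$.

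Step 4. \emph{The point spectrum.} The operator $B_0=LP-A=\cJ(H-\sgn H)P$ equals $-\Delta$ plus a localized operator. Suppose there are infinitely many orthogonal eigenvectors $\varphi_j\in PL^2$, with eigenvalues $\kappa_j$ and $\|\nabla\varphi_j\|_2=1$. By \eqref{vireig}, a subsequence has a weak limit $\varphi\neq0$ in $\dot H^1$. For $v\in PH^1$, let $v_j$ be its component along $\varphi_j$. Then
\[
|(B_0\varphi_j,v)|^2=|(B_0\varphi_j,\varphi_j)|\cdot\bigl||\kappa_j|-1\bigr|\,(Av_j,v_j)\to0,
\]
because $\sum(1+|\kappa_j|)(Av_j,v_j)<\infty$. So $B_0\varphi=0$. By Step 3, $\varphi\in PH^2$ and $|H|\varphi=\varphi$, contrary to Proposition \ref{prop:inner} b). Thus $\dim X_d<\infty$.

In each pair of coupled modes, an eigenvector solves a system of ODEs with an exponentially decaying potential, and $\kappa\ne\pm1$. By Levinson's theorem it decays exponentially. Hence the eigenprojections are localized.

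Step 5. \emph{The form $B$.} Set $B=\cJ g(H)P$, where $g(\kappa)=\sgn\kappa$ if $\kappa$ is an eigenvalue and $g(\kappa)=\kappa-\sgn\kappa$ otherwise. Then $B\ge0$, and $B-B_0$ is localized. If $w\in P\dot H^1$ and $\langle Bw,w\rangle=0$, then $Bw=0$. Step 3 gives $w\in H^2$, so $g(H)w=0$ and $w=0$. By compactness, $B$ is coercive on $P\dot H^1$. The spectral measure of $w\in PH^1$ with respect to $B$ is $|g|$ times its spectral measure with respect to $A$. The last assertion follows by density.
\end{proof}

\section{The approximate two-bubble}

Given parameters $\gamma,\mu,\Theta,\lambda,b$ depending on time, we set
\[
\sigma=\lambda/\mu,\qquad\eps=\sigma^{m+1},\qquad\phi=\gamma-\Theta,\qquad ds=\lambda^{-2}dt .
\]
We work in the inner variables $v=\bg_{\Theta,\lambda}^{-1}u$, $y=x/\lambda$. Put
\[
\nu_1=\mu\dot\mu,\qquad\vartheta_1=\mu^2\dot\gamma-1,\qquad\nu_2=\lambda_s/\lambda,\qquad\vartheta_2=\Theta_s-1 ,
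\]
\[
\Mod_1=|\nu_1|+|\vartheta_1|,\qquad\Mod_2=|\nu_2+b|+|\vartheta_2|+|b_s+b^2| .
\]
Then NLS becomes $Dv=i(\Delta v+f(v))$ with $D=\partial_s-\nu_2\Lambda+i(1+\vartheta_2)$, and
\begin{equation}\label{sphi}
\sigma_s/\sigma=\nu_2-\sigma^2\nu_1,\qquad\phi_s=\sigma^2-1+\sigma^2\vartheta_1-\vartheta_2 .
\end{equation}
The outer vortex is now
\[
Z=e^{i\phi}\sigma W(\sigma y)=\eps e^{i\phi}W_\sigma,\qquad W_\sigma=\sigma^{-m}W(\sigma y).
\]
As $\sigma\to0$, $W_\sigma$ converges locally to $W_0$, a positive multiple of $r^me^{im\theta}$. Note that
\begin{equation}\label{Z}
|Z|\lsm\min(\sigma,\eps|y|^m),\qquad|\nabla Z|\lsm\min(\sigma^2,\eps|y|^{m-1}).
\end{equation}

The response of the inner vortex to $Z$ is $\eps\psi_\sigma$, where $\psi_\sigma=e^{i\phi}\psi_\sigma^++e^{-i\phi}\psi_\sigma^-$. Here $\psi^+_\sigma$ is in mode $m=n+J$, $\psi^-_\sigma$ is in mode $n-J$, both have real radial profiles, and
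\begin{equation}\label{psi}
\begin{cases}
(-\Delta+\sigma^2)\psi^+_\sigma=2|Q|^2(W_\sigma+\psi_\sigma^+)+Q^2\overline{\psi_\sigma^-},\\
(-\Delta+2-\sigma^2)\psi^-_\sigma=2|Q|^2\psi_\sigma^-+Q^2\overline{(W_\sigma+\psi_\sigma^+)} .
\end{cases}
\end{equation}
We write $\Phi_\sigma=e^{i\phi}W_\sigma+\psi_\sigma$. By Proposition \ref{prop:inner} a) and the Lax--Milgram theorem, \eqref{psi} has a unique finite energy solution for $0\le\sigma\le1$. In the Appendix we prove that
\begin{equation}\label{psibd}
|\nabla^k\psi_\sigma|\lsm\jy^{-m-k}\ \ (k\le2),\qquad\|\partial_\sigma\psi_\sigma\|_\sigma\lsm1,\qquad\|\jy(\psi_\sigma-\psi_0)\|_{H^2}\to0
\end{equation}
as $\sigma\to0$. The next lemma says that the interaction is attractive.

\begin{lemma}\label{lem:sign}
There is $c_*>0$ such that, for every $\phi$,
\[
\|\nabla\psi_0\|_2^2+\tfrac12\langle(y\cdot\nabla V)\Phi_0,\Phi_0\rangle=-(m+1)c_* .
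\]
\end{lemma}

\begin{proof}
By integration in $\theta$, the left side does not depend on $\phi$, so we take $\phi=0$. For $\tau>0$, let $V_{[\tau]}=\tau^2V(\tau y)$ and
\[
\mathfrak J_\tau(\psi)=\|\nabla\psi\|_2^2+2\tau^2\|\psi^-\|_2^2-\langle V_{[\tau]}(W_0+\psi),W_0+\psi\rangle ,
\]
where $\psi=\psi^++\psi^-$ has the same modes as above. By Proposition \ref{prop:inner} a), $\mathfrak J_1$ is strictly convex, and by \eqref{psi} its minimizer is $\psi_0$. Thus
\[
-c_*:=\mathfrak J_1(\psi_0)\le\mathfrak J_1(0)=-2\|QW_0\|_2^2<0 .
\]
Since $W_0$ is homogeneous of degree $m$, scaling gives $\min\mathfrak J_\tau=-\tau^{-2m}c_*$. So $\mathfrak J_\tau(\psi_0)\ge-\tau^{-2m}c_*$, with equality at $\tau=1$. Comparing derivatives at $\tau=1$,
\[
4\|\psi_0^-\|_2^2-\langle(2V+y\cdot\nabla V)\Phi_0,\Phi_0\rangle=2mc_* .
\]
Subtracting half of this from $\mathfrak J_1(\psi_0)=-c_*$ proves the lemma.
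\end{proof}

Our approximate solution and its error are
\[
U=Z+Q^b+\eps\psi_\sigma,\quad Q^b=e^{-ib|y|^2/4}Q,\qquad\cR=-DU+i(\Delta U+f(U)).
\]
Let $V'=f'(U)-V-f'(Z)$. Its leading terms are the symmetric localized operators
\[
V_1w=-\tfrac i2|y|^2Q^2\bar w,\qquad V_2(\phi)w=4\Re(\bar Q\Phi_0)w+2Q\Phi_0\bar w .
\]
We also define
\[
F_1(\phi)=(m+1-\Lambda)\psi_0+iV_1\Phi_0,\qquad F_2(\phi)=i(2Q|\Phi_0|^2+\bar Q\Phi_0^2).
\]
These are trigonometric polynomials in $\phi$ of degree at most 2, with coefficients in $H^1$. The following rule will be important:
\begin{equation}\label{rule}
\text{in $F_1$ and $F_2$, the coefficient of $e^{ij\phi}$ is in mode $n+jJ$.}
\end{equation}
In $F_1$ only $j=\pm1$ occur.

\begin{lemma}\label{lem:error}
Assume $|b|\lsm\eps$. As $\sigma\to0$,
\begin{equation}\label{Vprime}
\|(V'-bV_1-\eps V_2)w\|_\sigma\le o(\eps)\|w\|_\sigma .
\end{equation}
Moreover, $\cR=\cR_1+\cR_2+\cR_3$, where
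\begin{gather*}
\cR_1=\sigma^2(\nu_1\Lambda Z-i\vartheta_1Z),\qquad
\cR_2=\tfrac i4(b_s+b^2)|y|^2Q^b+(\nu_2+b)\Lambda Q^b-i\vartheta_2Q^b,\\
\|\cR_3-\eps bF_1-\eps^2F_2\|_\sigma\le o(\eps^2)+C\eps(\Mod_2+\sigma^2\Mod_1).
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{Z} and \eqref{psibd}, we have $|Z||\eps\psi_\sigma|\lsm\eps^2$, with gradient $O(\eps^2/\jy)$. The same holds for $|\eps\psi_\sigma|^2$. The other terms of $V'$ contain a factor $Q$, and they add up to $bV_1+\eps V_2$ with an exponentially decaying error of size $o(\eps)$. This and \eqref{hardy} give \eqref{Vprime}.

The equations of $W$ and $Q$ show that $\cR_1$ and $\cR_2$ are exactly the errors of $Z$ and $Q^b$. System \eqref{psi} can be written as
\[
(\sigma^2-1)\partial_\phi\psi_\sigma+i\psi_\sigma=i(\Delta\psi_\sigma+V\Phi_\sigma).
\]
So, by \eqref{sphi} and \eqref{psibd},
\[
-D(\eps\psi_\sigma)+i\eps(\Delta\psi_\sigma+V\Phi_\sigma)=\eps b(m+1-\Lambda)\psi_0
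\]
up to an admissible error. What remains is $i$ times
\[
\eps(f'(Q^b)-V)\Phi_\sigma+\eps^2(2Q^b|\Phi_\sigma|^2+\overline{Q^b}\Phi_\sigma^2)+\bigl(f(Z+\eps\psi_\sigma)-f(Z)\bigr).
\]
The first two terms give $i\eps bV_1\Phi_0+\eps^2F_2+o(\eps^2)$. The last one is $O(\eps^2|Z|+\eps^3\jy^{-3m})$, with a corresponding bound on the gradient. Its norm $\|\cdot\|_\sigma$ is $O(\sigma\eps^2)$.
\end{proof}

\section{Modulation analysis}

We will solve NLS backward from $t=0$. We write $v=U+w$ and impose
\begin{equation}\label{ortho}
w\perp\{iZ,\ \Lambda Z,\ |y|^2Q,\ i\Lambda Q,\ i\rho\}.
\end{equation}
Let $\tilde w=\bg_{\gamma,\mu}^{-1}\bg_{\Theta,\lambda}w$ be the same error in the outer variables, so that $\|\tilde w\|_{H^1}=\|w\|_\sigma/\sigma$. We set
\[
a=\langle w,Q\rangle,\qquad\xi^\pm=\xi^\pm(\tilde w),\qquad b_0=\sqrt{4c_*/I},
\]
\[
e_0=\tfrac12\bigl(\|\nabla\psi_0\|_2^2-\langle V\Phi_0,\Phi_0\rangle\bigr).
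\]

We use small constants $\sigma_*\ll\sigma_0\ll\delta\ll1$. Implicit constants do not depend on them. The symbol $o(1)$ denotes a quantity that tends to zero with $\sigma_0$, uniformly in $\sigma_*$ and in the data.

\textbf{The data.} Fix a Schwartz function $\tilde\rho$ in mode $n$, with real profile, such that $\langle\tilde\rho,Q\rangle=1$ and $\langle\tilde\rho,|y|^2Q\rangle=0$. For $\alpha\in\C^2$ with $|\alpha|\le1$, we take at $t=0$
\begin{equation}\label{data}
\begin{gathered}
\mu=1,\qquad\gamma=\Theta=0,\qquad\lambda=\sigma_*,\qquad b=b_0\eps,\\
w=(\tfrac I8b_0^2+e_0)\eps^2\tilde\rho+\sigma_*(c_1Y_1+c_2Y_2)(\sigma_*y).
\end{gathered}
\end{equation}
The numbers $c_1,c_2\in\C$ are chosen so that $\xi^-(0)=\delta^2\sigma_*^m\alpha$. They are affine in $\alpha$ and of size $O(\delta^2\sigma_*^m)$. These data are in $H^2\cap\Sigma$, they satisfy \eqref{ortho}, and $\|w(0)\|_\sigma\lsm\delta^2\eps$.

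In this section and the next, we assume that on an interval $[t_1,0]$
\begin{equation}\label{boot}
\begin{gathered}
\tfrac12\sigma_*\le\sigma\le\sigma_0,\qquad|\mu-1|\le\delta,\qquad|b/\eps-b_0|\le b_0/2,\\
\|w\|_\sigma\le\delta\eps,\qquad|\xi^-|\le\delta^2\sigma^m .
\end{gathered}
\end{equation}
The equation of $w$ is
\begin{equation}\label{eqw}
w_s=\cL w+if'(Z)w+\nu_2\Lambda w-i\vartheta_2w+iV'w+iN+\cR,
\end{equation}
where $N=2U|w|^2+\bar Uw^2+|w|^2w$. We have $|U|\lsm\jy^{-1}$ and $|\nabla U|\lsm\jy^{-2}$. Hence \eqref{hardy} gives $\|f'(U)w\|_\sigma\lsm\|w\|_\sigma$ and
\begin{equation}\label{N}
\sigma\|N\|_2+\|\jy^{-1}N\|_2\lsm\delta^2\eps^2,\qquad\|\nabla N\|_2\lsm\delta\eps(\delta\eps+\|\nabla w\|_4).
\end{equation}

We start with the consequences of the conservation laws.

\begin{lemma}\label{lem:cons}
We have $|E(u)|\lsm\sigma_*^{2m}$ and
\[
a=\tfrac I8b^2+e_0\eps^2+O(\delta\eps^2),\qquad|\langle w,Z\rangle|\lsm\sigma^{2m}.
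\]
\end{lemma}

\begin{proof}
Let $M_*=M(u)-M(W)-M(Q)$. The function $Q^b$ is orthogonal to $Z$ and $\psi_\sigma$. By \eqref{psibd}, $\eps|\langle Z,\psi_\sigma\rangle|\lsm\sigma^{2m}$. Therefore
\begin{equation}\label{mass}
M_*=2\langle w,Z\rangle+2a+O(\sigma^{2m}).
\end{equation}
Next, $Z$ is a critical point of $S=E+\frac{\sigma^2}2M$. Put $\omega=\eps\psi_\sigma+w$. Expanding $S(Z+Q^b+\omega)$, and using that $Z$ has no mode $n$ component, we find
\[
S(v)=S(Z)+S(Q^b)+S'(Q^b)\omega+\tfrac12\|\omega\|_\sigma^2-\tfrac12\langle f'(Q^b)(Z+\omega),Z+\omega\rangle+O(\delta\eps^2).
\]
Indeed, the remainder is bounded by $\int|Z|^2|\omega|^2+|\omega|^4+|Q|(|Z|+|\omega|)^3$. Now $E(Z)=0$, $E(Q^b)=\frac I8b^2$, $S'(Q^b)\psi_\sigma=0$, and $S'(Q^b)w=(\sigma^2-1)a+O(\delta\eps^2)$. Thus
\begin{equation}\label{energy}
\lambda^2\bigl(E(u)+\tfrac1{2\mu^2}M_*\bigr)=\tfrac I8b^2+e_0\eps^2-(1-\sigma^2)a+O(\delta\eps^2).
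\end{equation}
Evaluating \eqref{mass} and \eqref{energy} at $t=0$ gives $M_*=O(\sigma_*^{2m})$ and $E(u)+\frac12M_*=O(\delta\sigma_*^{2m})$. By \eqref{boot}, the left side of \eqref{energy} is then $O(\delta\eps^2)$ on $[t_1,0]$. This gives the formula for $a$, and \eqref{mass} gives the bound on $\langle w,Z\rangle$.
\end{proof}

\begin{lemma}\label{lem:mod}
The modulation parameters obey
\begin{gather}
\Mod_1\lsm\sigma^m,\qquad\Mod_2\lsm\eps^2,\label{mod}\\
b_s=-(m+1)b_0^2\eps^2+O(\delta\eps^2),\label{bs}\\
\mu^2\dot\xi_j^\pm=\zeta_j^\pm\xi_j^\pm+O(\sigma^{m+1}).\label{xi}
\end{gather}
\end{lemma}

\begin{proof}
We pair \eqref{eqw} with $|y|^2Q$, $i\Lambda Q$ and $i\rho$. By \eqref{alg} and \eqref{ortho}, the term $\cL w$ contributes $0$, $2a$ and $0$. The term $\cR_1$ is in mode $m$ and does not contribute. By \eqref{pairings}, $\cR_2$ gives an invertible linear combination of the quantities in $\Mod_2$. Since $a=O(\eps^2)$, Lemma \ref{lem:error} and \eqref{N} yield
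\[
\Mod_2\lsm\eps^2+\eps(\Mod_2+\sigma^2\Mod_1).
\]

In the outer variables,
\begin{equation}\label{eqwt}
\mu^2\partial_t\tilde w=-iL_m\tilde w+(\nu_1\Lambda-i\vartheta_1)(W+\tilde w)+\tilde F,
\end{equation}
where $\tilde F=\sigma^{-2}\bg_{\gamma,\mu}^{-1}\bg_{\Theta,\lambda}(iVw+iV'w+iN+\cR_2+\cR_3)$. A Schwartz function $Y$ in our class vanishes at the origin, so $|\sigma Y(\sigma y)|\lsm\sigma^2|y|$. We use this for the term $Vw$, and we estimate the other terms in $L^2$. Since $\sigma^{-3}\eps^2\le\eps$, we get
\[
|\langle\tilde F,Y\rangle|\lsm\eps+\sigma^{-2}\Mod_2+\sigma^m\Mod_1 .
\]
Pairing \eqref{eqwt} with $iW$ and $\Lambda W$ gives
\[
\Mod_1\lsm\sigma^m(1+\Mod_1)+\sigma^{-2}\Mod_2 .
\]
The two inequalities for $\Mod_1$ and $\Mod_2$ imply \eqref{mod}. Applying $\xi_j^\pm$ to \eqref{eqwt} gives \eqref{xi}, because $\xi_j^\pm$ vanishes on the mode $m$.

Finally, we return to the pairing of \eqref{eqw} with $i\Lambda Q$. It reads
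\[
\tfrac I4(b_s+b^2)=2a+\eps^2\langle F_2,i\Lambda Q\rangle+O(\delta\eps^2).
\]
A direct computation shows that $\langle F_2,i\Lambda Q\rangle=\frac12\langle(2V+y\cdot\nabla V)\Phi_0,\Phi_0\rangle$. When we insert the value of $a$, the terms in $b^2$ cancel, and
\[
\tfrac I4b_s=\eps^2\bigl(\|\nabla\psi_0\|_2^2+\tfrac12\langle(y\cdot\nabla V)\Phi_0,\Phi_0\rangle\bigr)+O(\delta\eps^2).
\]
Lemma \ref{lem:sign} now gives \eqref{bs}.
\end{proof}

The same computation shows that the Jacobian of \eqref{ortho} with respect to the five parameters is invertible under \eqref{boot}. By the implicit function theorem, the decomposition can be continued as long as \eqref{boot} holds, and it depends continuously on the data. From \eqref{sphi} and \eqref{mod} we obtain
\begin{equation}\label{clock}
\sigma_s/\sigma=-b+o(\eps),\qquad-\dot\sigma\sim\sigma^m,\qquad\phi_s=-1+o(1).
\end{equation}
In particular, $\sigma$ increases backward in time.

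\section{The averaged energy estimate}

Let $L_Z=-\Delta+\sigma^2-f'(Z)$ and
\[
\cH=L_Z+K+\sigma^2K_0=B+\sigma^2A-f'(Z).
\]
The first expression shows that $\cH$ is the outer Hessian, up to an operator localized at the inner bubble. The second shows that it is conserved by the inner flow, up to a term that is negligible near that bubble. We define
\[
\cE=\frac1{2\lambda^2}\bigl\langle(\cH-bV_1-\eps V_2(\phi))w,w\bigr\rangle .
\]

\begin{lemma}\label{lem:coer}
We have
\[
\|w\|_\sigma^2\le C\lambda^2\cE+C\bigl(a^2+\sigma^2\langle w,Z\rangle^2+\sigma^2|\xi^+|^2+\sigma^2|\xi^-|^2\bigr).
\]
\end{lemma}

\begin{proof}
Take radial cutoffs with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_j|\lsm(|y||\log\sigma|)^{-1}$, such that $\chi_2=1$ for $|y|\le\sigma^{-1/3}$ and $\chi_2=0$ for $|y|\ge\sigma^{-2/3}$. By \eqref{hardy}, $\|w\nabla\chi_j\|_2$ and $\sigma\|\chi_2w\|_2$ are $o(\|w\|_\sigma)$. Since $K$ and $K_0$ are localized,
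\[
2\lambda^2\cE=\langle L_Z\chi_1w,\chi_1w\rangle+\langle B\chi_2w,\chi_2w\rangle+o(\|w\|_\sigma^2).
\]
We apply the rescaled form of \eqref{coerW} to the first term and \eqref{cons} to the second. Removing the cutoffs from the finitely many pairings costs $o(\|w\|_\sigma^2)$. The lemma then follows from \eqref{ortho}.
\end{proof}

To describe the derivative of $\cE$, we introduce
\begin{align*}
\mathcal C_1(w)&=\langle(B-L)w,iV_1w\rangle+\langle Kw,w-\Lambda w\rangle,\\
\mathcal C_2(\phi,w)&=\langle(B-L)w,iV_2w\rangle+\tfrac12\langle(\partial_\phi V_2)w,w\rangle,\\
\cD(\beta,\phi,w)&=\beta\,\mathcal C_1(w)+\mathcal C_2(\phi,w)+\langle Bw,\beta F_1(\phi)+F_2(\phi)\rangle .
\end{align*}
The operator $B-L+1$ is localized. Hence $\mathcal C_1$ and $\mathcal C_2$ are compact quadratic forms on $\dot H^1$, and $\cD$ is continuous under weak convergence of $w$ in $\dot H^1$.

\begin{lemma}\label{lem:der}
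We have
\[
\lambda^2\cE_s=\eps^3\cD(b/\eps,\phi,w/\eps)+O\bigl(\delta^2\eps^2(\delta\eps+\|\nabla w\|_4)\bigr)+o(\eps^3).
\]
Moreover, on any interval of length at most one in $s$, $\|\nabla w\|_{L^4_{s,y}}\lsm\delta\eps$.
\end{lemma}

\begin{proof}
Let $F=iV'w+iN+\cR$. Equation \eqref{eqw} can also be written as
\[
Dw-i\sigma^2w=-iL_Zw+iVw+F .
\]
We differentiate the term containing $L_Z$ in the original variables. By gauge invariance, the rotation of the outer vortex at speed $\mu^{-2}$ is accounted for by the term $i\sigma^2w$. So
\[
\lambda^2\frac d{ds}\frac{\langle L_Zw,w\rangle}{2\lambda^2}=\langle L_Zw,iVw+F\rangle+O(\sigma^4\Mod_1\|w\|_2^2),
\]
and the last term is $O(\sigma\eps^3)$. For $K_\sigma=K+\sigma^2K_0$, we use \eqref{eqw} and \eqref{mod}:
\[
\lambda^2\frac d{ds}\frac{\langle K_\sigma w,w\rangle}{2\lambda^2}=\langle K_\sigma w,\cL w+if'(Z)w+F\rangle+b\langle Kw,w-\Lambda w\rangle+o(\eps^3).
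\]
When we add these identities, the largest terms cancel. Indeed, by \eqref{cons},
\[
\langle(-\Delta+\sigma^2)w,iVw\rangle+\langle K_\sigma w,\cL w\rangle=\langle(B+\sigma^2A)w,\cL w\rangle=0 .
\]
By \eqref{Z}, the cross terms $\langle f'(Z)w,iVw\rangle$ and $\langle K_\sigma w,if'(Z)w\rangle$ are $O(\eps^4)$. Therefore
\begin{equation}\label{dH}
\lambda^2\frac d{ds}\frac{\langle\cH w,w\rangle}{2\lambda^2}=\langle\cH w,F\rangle+b\langle Kw,w-\Lambda w\rangle+o(\eps^3).
\end{equation}

We now examine $\langle\cH w,F\rangle$. The form $\cH$ is uniformly bounded for the norm $\|\cdot\|_\sigma$, so the contribution of $N$ is controlled by \eqref{N}. Since $L_Z(iZ)=0$ and $L_Z\Lambda Z=-2\sigma^2Z$, Lemma \ref{lem:cons} gives
\[
\langle\cH w,\cR_1\rangle=-2\sigma^4\nu_1\langle w,Z\rangle+\langle K_\sigma w,\cR_1\rangle=O(\sigma\eps^3).
\]
Up to $O(\eps^3)$, the term $\cR_2$ is an element of $X_0$ of size $O(\eps^2)$. As $A$ and $B$ vanish on $X_0$, we get $\langle\cH w,\cR_2\rangle=O(\eps^4)$. By Lemma \ref{lem:error}, the remaining terms equal
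\[
\langle Bw,i(bV_1+\eps V_2)w+\eps bF_1+\eps^2F_2\rangle+o(\eps^3).
\]

Finally, $\|e^{-c\jy}(w_s-\cL w)\|_2\lsm\eps^2$ for every $c>0$. Together with \eqref{clock}, this shows that the correction term in $\cE$ contributes
\[
-\langle Lw,i(bV_1+\eps V_2)w\rangle+\tfrac\eps2\langle(\partial_\phi V_2)w,w\rangle+o(\eps^3).
\]
Adding this to \eqref{dH} proves the first claim.

For the second, note that $\lambda$ and $\eps$ are essentially constant on the interval. We have $Dw=i\Delta w+if'(U)w+iN+\cR$ with $\|f'(U)w\|_\sigma+\|\cR\|_\sigma\lsm\delta\eps$. We apply the Strichartz estimate to the gradient in the original variables, rescale, and use \eqref{N}. This gives $\|\nabla w\|_{L^4_{s,y}}\lsm\delta\eps+\delta\eps\|\nabla w\|_{L^4_{s,y}}$, and the claim follows.
\end{proof}

Under \eqref{boot} the term $\eps^3\cD$ has size $\delta\eps^3$, which is too large to close the estimate. The next lemma shows that its average has the right sign.

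\begin{lemma}\label{lem:avg}
We have
\[
\liminf_{\tau\to\infty}\ \inf\ \frac1\tau\int_0^\tau\cD(\beta,\phi_0-s,e^{s\cL}w_0)\,ds\ge0,
\]
where the infimum is over $0\le\beta\le2b_0$, $\phi_0\in\R$, and $w_0\in P\dot H^1$ with $\|\nabla w_0\|_2\le1$.
\end{lemma}

\begin{proof}
We use the RAGE theorem \cite[Theorem XI.115]{RSIII}: if $C$ is compact, the time average of $\|Ce^{s\cL}w_0\|$ tends to zero, uniformly for $w_0$ in the unit ball of the continuous spectral subspace. The coefficients of $\cD$ are compact forms and bounded linear functionals. So by Proposition \ref{prop:forms}, we may assume $w_0\in X_d$. Then
\[
w(s)=e^{s\cL}w_0=\sum_\kappa(p_\kappa\cos\kappa s+p'_\kappa\sin\kappa s)
\]
is a finite sum over positive eigenvalues, with Schwartz coefficients, and $Bw=Aw$. The averages converge uniformly, so we only need to compute the means. By Proposition \ref{prop:inner} b), the part of $w$ in $X^\perp$ contains only frequencies $\kappa>2$. The same is true of $Aw$.

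Consider first the linear terms. By \eqref{rule}, the mode $n$ part of $\beta F_1+F_2$ is constant in time, and its part in $X^\perp$ has frequencies $1$ and $2$. Neither resonates with the corresponding part of $Aw$. So these terms have mean zero.

For the quadratic terms, we have along the linear flow
\begin{align*}
\mathcal C_1&=\langle Aw,iV_1w-\Lambda w\rangle+\langle Bw,w\rangle-\tfrac12\tfrac d{ds}\langle V_1w,w\rangle,\\
\mathcal C_2&=\langle Aw,iV_2w\rangle-\tfrac12\tfrac d{ds}\langle V_2w,w\rangle .
\end{align*}
In the first line we used $\langle-\Delta w,w-\Lambda w\rangle=0$. Let $w^\varsigma$ be obtained from $w$ by replacing every $\kappa s$ by $\kappa s+\varsigma$. Since $-iA=\cL|H|^{-1}$ on $X_d$, we have $-iAw=\partial_\varsigma w^\varsigma|_{\varsigma=0}$. Hence, for any symmetric operator $S$,
\[
\langle Aw,iSw\rangle=\tfrac12\partial_\varsigma\langle Sw^\varsigma,w^\varsigma\rangle\big|_{\varsigma=0}.
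\]
Terms with a frequency $\kappa-\kappa'$ do not depend on $\varsigma$. So this expression contains only the frequencies $\kappa+\kappa'$.

Taking $S=V_1+i\Lambda$, we see that the mean of $\mathcal C_1$ is $\langle Bw_0,w_0\rangle\ge0$. For $\mathcal C_2$, write $V_2=S'\cos\phi+S''\sin\phi$. By integration in $\theta$, neither $S'$ nor $S''$ couples the mode $n$ to itself. Thus only frequencies $\kappa+\kappa'>2$ occur, and these do not resonate with the frequency $1$ of $\phi$. So $\mathcal C_2$ has mean zero.
\end{proof}

\begin{proposition}\label{prop:energy}
If $\sigma_0$ is small enough depending on $\delta$, then $\cE(t)\le C\delta^3\sigma(t)^{2m}$ on $[t_1,0]$.
\end{proposition}

\begin{proof}
Fix $\tau\ge1$ such that the infimum in Lemma \ref{lem:avg} is at least $-\delta^3$. We claim that, for small $\sigma_0$, on every window $[s_0,s_0+\tau]$ on which \eqref{boot} holds,
\begin{equation}\label{window}
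\frac1\tau\int_{s_0}^{s_0+\tau}\cD(b/\eps,\phi,w/\eps)\,ds\ge-2\delta^3 .
\end{equation}

Suppose not, and take a sequence of counterexamples with $\sigma_0\to0$. By \eqref{mod} and \eqref{clock}, along a subsequence we have, uniformly for $0\le s\le\tau$,
\[
\frac{\eps(s_0+s)}{\eps(s_0)}\to1,\qquad\frac b\eps(s_0+s)\to\beta\in[0,2b_0],\qquad e^{i\phi(s_0+s)}\to e^{i(\phi_0-s)} .
\]
The functions $w(s_0+s)/\eps(s_0)$ are bounded in $\dot H^1$. By \eqref{eqw}, they solve $w_s=\cL w$ up to an error that tends to zero in $L^2_{loc}$. So a further subsequence converges weakly in $\dot H^1$, for every $s$, to a solution of the linear equation. Since $V$ is bounded on $\dot H^1$, this solution is $e^{s\cL}w_0$, where $\|\nabla w_0\|_2\le\delta$. By \eqref{ortho} and $a=O(\eps^2)$, we have $w_0=Pw_0$. The weak continuity of $\cD$ now contradicts the choice of $\tau$. This proves \eqref{window}.

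Lemma \ref{lem:der} and \eqref{window} give, on each window,
\[
\cE(s_0+\tau)-\cE(s_0)\ge-C\delta^3\int_{s_0}^{s_0+\tau}\eps^3\lambda^{-2}ds .
\]
We cover the interval between $t$ and $0$ by such windows and one shorter interval. On the latter, $\cE$ changes by $O(\tau\eps^3\lambda^{-2})=o(\sigma^{2m})$. By \eqref{clock}, $\eps^3\lambda^{-2}ds\sim\sigma^{2m-1}|d\sigma|$. Since $|\cE(0)|\lsm\delta^4\sigma_*^{2m}$, summing over the windows proves the proposition.
\end{proof}

\section{Construction of the blowup solutions}

\begin{proposition}\label{prop:uniform}
There are $\delta,\sigma_0>0$ such that, for every $\sigma_*<\sigma_0$, one can choose $\alpha$ in \eqref{data} for which \eqref{boot} holds on an interval $[t_1,0]$ with $\sigma(t_1)=\sigma_0$. On this interval, $|\mu-1|\lsm\sigma$.
\end{proposition}

\begin{proof}
For $|\alpha|\le1$, let $[t_1(\alpha),0]$ be the maximal interval on which the decomposition exists and \eqref{boot} holds. It is bounded, by \eqref{clock}. The solution extends beyond it because its $H^1$ norm is bounded there. We first improve the bounds in \eqref{boot}.

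By \eqref{clock}, $\sigma\ge\sigma_*$. By \eqref{mod} and \eqref{clock}, $|\dot\mu|\lsm|\dot\sigma|$, so $|\mu-1|\lsm\sigma$. By \eqref{bs} and \eqref{clock},
\[
\frac d{ds}(b^2-b_0^2\eps^2)=2b\bigl(b_s+(m+1)b_0^2\eps^2\bigr)+o(\eps^3)=O(\delta\eps^3).
\]
This quantity vanishes at $t=0$ and $-\eps_s\sim\eps^2$, so $|b^2-b_0^2\eps^2|\lsm\delta\eps^2$. Integrating \eqref{xi} backward, we get
\[
|\xi^+(t)|\le|\xi^+(0)|+C\sigma(t)^{m+1}\lsm\delta^2\sigma(t)^m .
\]
Lemmas \ref{lem:cons} and \ref{lem:coer} and Proposition \ref{prop:energy} then give $\|w\|_\sigma^2\lsm\delta^3\eps^2$. We fix $\delta$ small, and then $\sigma_0$ small. With these choices, at $t_1(\alpha)$ either $\sigma=\sigma_0$ or $|\xi^-|=\delta^2\sigma^m$.

Suppose $\sigma(t_1(\alpha))<\sigma_0$ for every $\alpha$. Let $\Xi=\xi^-/(\delta^2\sigma^m)$, so that $\Xi(0)=\alpha$. By \eqref{xi} and \eqref{clock}, we have $\frac d{dt}|\Xi|^2\le-c<0$ whenever $|\Xi|=1$. Thus, backward in time, $\Xi$ leaves the unit ball transversally. It follows that $t_1(\alpha)$ is continuous, and that $t_1(\alpha)=0$ when $|\alpha|=1$. Then $\alpha\mapsto\Xi(t_1(\alpha))$ is a continuous retraction of the closed unit ball of $\C^2$ onto its boundary. This contradicts Brouwer's theorem.
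\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
We apply Proposition \ref{prop:uniform} along a sequence $\sigma_*\to0$, and translate time so that $t_1=0$. We obtain solutions $u_k$ on $[0,T_k]$. By \eqref{clock}, with constants independent of $k$,
\[
\lambda_k(t)\sim\sigma_k(t)\sim(1+t)^{-\frac1{m-1}},\qquad 1+T_k\sim\sigma_*^{1-m}.
\]
The norm $\|\cdot\|_\sigma$ of $w$, $Q^b-Q$ and $\eps\psi_\sigma$ is $O(\eps)$. Hence
\begin{equation}\label{close}
\|u_k(t)-\bg_{\gamma_k,\mu_k}W-\bg_{\Theta_k,\lambda_k}Q\|_{H^1}\lsm\lambda_k^m,\qquad|\mu_k-1|\lsm\lambda_k .
\end{equation}

Next we bound the variance. At time $T_k$, the data \eqref{data} satisfy $\|xu_k\|_2\lsm1$. There $v=Z+Q+h$ with $\|h\|_2+\|\Lambda h\|_2\lsm\sigma_*^m$. Since $Z$ and $Q$ have real profiles and different modes,
\[
\Bigl|\Im\int\bar u_k\,x\cdot\nabla u_k\,dx\Bigr|\lsm\sigma_*^m\qquad\text{at }t=T_k.
\]
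By \eqref{virial} and Lemma \ref{lem:cons}, for all $t\in[0,T_k]$,
\begin{equation}\label{var}
\|xu_k(t)\|_2^2\lsm1+T_k\sigma_*^m+T_k^2\sigma_*^{2m}\lsm1 .
\end{equation}

So $u_k(0)$ is bounded in $\Sigma$, and a subsequence converges in $L^2$ to some $u_0\in\Sigma$. By \eqref{close}, the $u_k$ are bounded in $H^1$ on every compact time interval. On bounded sets of $H^1$ the flow is Lipschitz continuous for the $L^2$ distance. Hence the solution $u$ with data $u_0$ is global forward in time, and $u_k(t)\rightharpoonup u(t)$ in $\Sigma$ for each $t\ge0$. By \eqref{mod} and the Arzel\`a--Ascoli theorem, we may assume that $\lambda_k,\mu_k,e^{i\gamma_k},e^{i\Theta_k}$ converge locally uniformly. The bounds \eqref{close} and \eqref{var} pass to the limit, and the theorem is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Let $u$ be given by Theorem \ref{thm:main2}. Then $\|\nabla u(t)\|_2\sim t^{\frac1{m-1}}$ for large $t$. Its image $\tilde u$ under \eqref{pc} is a solution in $C([-1,0);\Sigma)$. Since $\|xu\|_2$ is bounded,
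\[
\|\nabla\tilde u(t)\|_2=|t|^{-1}\|\nabla u(1/|t|)\|_2+O(1)\sim|t|^{-1-\frac1{m-1}}
\]
for $t$ close to $0$. The bound extends to $[-1,0)$ by continuity. Finally, $\|x\tilde u(t)\|_2\lsm|t|$ and the mass is conserved, so $|\tilde u(t)|^2\rightharpoonup M(\tilde u)\delta_0$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of \eqref{ringdecay}]
Write $q=q_\ell$ and $R=R_\ell$. By Lemma \ref{lem:ring}, $q^2\le\frac12$ for $|r-R|\ge C_0$, with $C_0$ independent of $\ell$. In this region $q$ is a subsolution of
\[
-\partial_r^2-\tfrac1r\partial_r+\tfrac{\ell^2}{r^2}+\tfrac12,
\]
and $e^{-|r-R|/2}$ is a supersolution. Since $q$ vanishes at $0$ and at infinity, the maximum principle gives $q\lsm e^{-|r-R|/2}$. For $r\ge R/2$, the ODE for $q$ has bounded coefficients, so $q'$ obeys the same bound. For $r\le R/2$, we have $q\lsm e^{-R/4}$ and
\[
|(r\partial_r)^2q|=|\ell^2+r^2-r^2q^2|\,q\lsm\ell^2e^{-R/4}.
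\]
Interpolation in the variable $\log r$ gives $|rq'|\lsm|\ell|e^{-R/4}$.
\end{proof}

\begin{lemma}[Persistence of non-real eigenvalues]\label{lem:persist}
Let $|\ell|\to\infty$ with $h/\ell\to k$ and $h\neq\pm\ell$. If the limit of $\cJ L_{\ell,h}$ has a non-real eigenvalue, then so does $\cJ L_{\ell,h}$ for large $|\ell|$.
\end{lemma}

\begin{proof}
We conjugate by $\sqrt r$ and set $r=R_\ell+\varrho$. The free parts of $L_{\ell,h}$ become the self-adjoint operators
\[
\mathsf h_\pm=-\partial_\varrho^2+1+\frac{(\ell\pm h)^2-1/4}{(R_\ell+\varrho)^2}
\]
on $L^2(-R_\ell,\infty)$. We extend functions by zero to $\R$. A non-real $z$ is an eigenvalue of $\cJ L_{\ell,h}$ exactly when $1-T_\ell(z)$ is not invertible, where
\[
T_\ell(z)=q_\ell\diag\bigl((\mathsf h_+-z)^{-1},(\mathsf h_-+z)^{-1}\bigr)q_\ell\begin{pmatrix}2&1\\1&2\end{pmatrix}.
\]
The operators $\mathsf h_\pm$ converge on the core $C_c^\infty(\R)$ to $-\partial_\varrho^2+1+(1\pm k)^2/2$. So their resolvents converge strongly. These resolvents are uniformly bounded from $L^2$ to $H^1$. With Lemma \ref{lem:ring} and \eqref{ringdecay}, this shows that the $T_\ell(z)$ are collectively compact and converge strongly together with their adjoints. Hence they converge in norm to the limiting operator $T(z)$, locally uniformly for $z\notin\R$.

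Let $z_0$ be the given eigenvalue. By the analytic Fredholm theorem, $1-T(z)$ is invertible on a small circle around $z_0$. So $(1-T_\ell(z))^{-1}$ is uniformly bounded on this circle for large $|\ell|$. Suppose $1-T_\ell$ were invertible on the whole disc along a subsequence. The maximum principle would then bound $(1-T_\ell(z_0))^{-1}$, and $1-T(z_0)$ would be invertible. This is a contradiction.
\end{proof}

\begin{proof}[Proof of \eqref{psibd}]
The Lax--Milgram theorem bounds $\|\nabla\psi_\sigma^\pm\|_2$ uniformly in $\sigma$. For a function in a single nonzero mode, this also bounds the $L^\infty$ norm. So the radial profile $g$ of $\psi_\sigma^\pm$ is bounded and solves
\[
-g''-\tfrac1rg'+\tfrac{\ell^2}{r^2}g+\omega g=O(e^{-r}),
\]
where $|\ell|\ge m$ and $\omega\in\{\sigma^2,2-\sigma^2\}$.

For $r\ge1$, a large multiple of $2r^{-m}-r^{-m-1}$ is a supersolution. Hence $|g|\lsm r^{-m}$. When $\omega>0$ and $r\ge C\omega^{-1/2}$, a large multiple of $\omega^{-1}r^{-m-2}$ is also a supersolution. Hence $\omega|g|\lsm r^{-m-2}$ for all $r\ge1$. The equation now gives $|g''+g'/r|\lsm r^{-m-2}$, and interpolation on dyadic intervals gives the bounds on $g'$ and $g''$. Near the origin we use elliptic regularity. This proves the first estimate in \eqref{psibd}. In particular, $\psi_\sigma$ is uniformly bounded in $L^2$.

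Next we differentiate \eqref{psi} in $\sigma$. The source terms are $\mp2\sigma\psi_\sigma^\pm$ and multiples of $Q^2$ or $|Q|^2$ times $\partial_\sigma W_\sigma$ or its conjugate, where $|\partial_\sigma W_\sigma|\lsm|y|^{m+1}$. The energy estimate gives $\|\partial_\sigma\psi_\sigma\|_\sigma\lsm1$. In the same way, $\psi_\sigma\to\psi_0$ in $\dot H^1$. By elliptic regularity the convergence holds in $H^2_{loc}$, and the pointwise bounds give the last statement of \eqref{psibd}.
\end{proof}

\end{document}
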